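\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\mfa{\mathfrak a}
\def\mfb{\mathfrak b}
\def\mfn{\mathfrak n}
\def\mfp{\mathfrak p}
\def\mfq{\mathfrak q}
\def\mfr{\mathfrak r}
\def\Spec{\operatorname{Spec}}
\def\Ass{\operatorname{Ass}}
\def\depth{\operatorname{depth}}
\def\ord{\operatorname{ord}}
\def\Div{\operatorname{div}}
\def\Tor{\operatorname{Tor}}
\let\epsilon\varepsilon

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Stable containment and resurgence of symbolic powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{symbolic power, stable Harbourne conjecture, resurgence, Rees valuation}
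\subjclass[2020]{primary 13A15, 13A18, 13B22}

\begin{abstract}
We prove the stable Harbourne conjecture for all regular rings, in equal and in mixed characteristic. If the associated primes of an ideal $I$ have height at most $h$, where $h\ge 2$, then $I^{(hn-C)}\subset I^n$ for every constant $C$ and all large $n$, and the resurgence of $I$ is smaller than $h$. The same containments hold for ideals of finite projective dimension in an arbitrary excellent domain. They follow from a strict inequality at each Rees valuation of $I$, which we obtain by thickening a curve inside a surface.
\end{abstract}
\maketitle

\section{Introduction}

The $n$-th symbolic power of an ideal $I$ in a Noetherian ring $R$ is
$$
I^{(n)}=\bigcap_{P\in\Ass(R/I)}\left(I^nR_P\cap R\right).
$$
The big height of $I$ is the largest height of a prime in $\Ass(R/I)$. In a regular ring it controls how far the symbolic powers can be from the ordinary powers.

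\begin{Theorem}(\cite{ELS}, \cite{HH3}, \cite{MS}, \cite{Mu})\label{ThmELS}
Let $I$ be an ideal of big height at most $h$ in a regular ring. Then $I^{(hn)}\subset I^n$ for all $n\ge 1$.
\end{Theorem}

Harbourne asked in \cite{B+} whether $hn$ can be lowered to $hn-h+1$ for radical homogeneous ideals. This is false, by examples in \cite{DST} and \cite{HSe}. Grifo proposed that it fails for only finitely many $n$.

\begin{Conjecture}(The stable Harbourne conjecture, \cite{G})\label{Conj}
Let $I$ be a radical ideal of big height $h$ in a regular ring. Then $I^{(hn-h+1)}\subset I^n$ for all $n\gg0$.
\end{Conjecture}

The case $h=1$ is trivial. For $h\ge 2$ it is also asked in \cite{G} whether $h-1$ can be replaced by an arbitrary constant. A still stronger question concerns the resurgence
$$
\rho(I)=\sup\left\{\frac mn\;\Big|\; I^{(m)}\not\subset I^n\right\}
$$
of Bocci and Harbourne \cite{BoH}. Theorem \ref{ThmELS} gives $\rho(I)\le h$. Whether this inequality is always strict is studied in \cite{GHM1}, \cite{DD} and \cite{HKZ}.

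The earlier results which we know of place hypotheses on $I$. Conjecture \ref{Conj} is true when $R/I$ is $F$-pure \cite{GH}, when $I^{(hm-h)}\subset I^m$ for a single $m$ \cite{G}, and for general sets of points in projective space \cite{BGHN}. Grifo, Huneke and Mukundan prove that $\rho(I)<h$ for several classes of ideals whose symbolic powers are saturations of their ordinary powers, including Gorenstein ideals of this kind (\cite{GHM1}, \cite{GHM2}).

We answer all three questions.

\begin{Theorem}\label{ThmA}
Let $R$ be a regular Noetherian ring and $I$ be an ideal of big height at most $h$, where $h\ge2$. Then the following hold.
\begin{enumerate}
\item[1)] For every integer $C$, we have $I^{(hn-C)}\subset I^n$ for all $n\gg 0$.
\item[2)] $\rho(I)<h$.
\end{enumerate}
In particular, Conjecture \ref{Conj} is true.
\end{Theorem}

The ring need not contain a field or be excellent, and the ideal need not be radical. Theorem \ref{ThmA} is deduced from a statement about integral closures, in which the ring may have arbitrary singularities. We write $\ell$ for analytic spread.

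\begin{Theorem}\label{ThmB}
Let $R$ be a Noetherian domain and $I$ be a nonzero proper ideal which is locally of finite projective dimension. Let $h\ge 2$ be an integer such that $\ell(IR_P)\le h$ for all $P\in\Ass(R/I)$. Then there exists $0<\epsilon<1$ such that
$$
I^{(m)}\subset\overline{I^n}\quad\mbox{ whenever }m\ge(h-\epsilon)n.
$$
\end{Theorem}

\begin{Corollary}\label{CorC}
With the assumptions of Theorem \ref{ThmB}, suppose that $R$ is excellent. Then for every integer $C$, we have $I^{(hn-C)}\subset I^n$ for all $n\gg0$.
\end{Corollary}

Containments for ideals of finite projective dimension in singular rings of characteristic $p$ are proven in \cite{HH3}, up to tight closure, and in \cite{GMS}, under assumptions on the $F$-singularities. For arbitrary ideals the slope must depend on the singularities of the ring; recent bounds of this type are in \cite{LP}. Example \ref{Ex2} shows that Corollary \ref{CorC} is false without finite projective dimension. Example \ref{Ex1} shows that $\epsilon$ must depend on $I$. Our results make no claim about any particular value of $n$.

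As in \cite{DFMS} and \cite{DD}, the problem reduces to the finitely many Rees valuations $v$ of $I$. Set
$$
\gamma_v(I)=\inf_{m\ge1}\frac{v(I^{(m)})}{m}.
$$
In a regular ring, Theorem \ref{ThmELS} gives $v(I)\le h\gamma_v(I)$. We show in Theorem \ref{ThmV} that this inequality is strict. For the ideal of a finite set of points in complex projective space and the order valuation at the origin, strictness is a theorem of Esnault and Viehweg \cite{EV}.

Part of our method resembles the proof by Cutkosky and Sarkar that a $\QQ$-divisorial filtration of maximal analytic spread has positive epsilon multiplicity \cite[Theorem 1.5]{CS}. They perturb a divisor by a small ample divisor to obtain a section which does not vanish along a given prime divisor $F$. They then multiply by powers of this section, and work on a thickening of $F$ whose order is a small multiple of $n$. We carry out similar steps on a resolution of a surface, with $F$ the strict transform of a curve which computes $v$. They add up the lengths of all layers of the thickening, while we need only one layer.

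The gain is easiest to see in characteristic $p$. Suppose that $R$ is regular and maps to $S=k[[t,s]]$, that $v$ is the $t$-adic order on the curve $s=0$, and that
$$
(s^b)\subset IS\subset(t^a,s),\qquad a=v(I).
$$
By \cite{HH3}, $I^{(hq)}\subset I^{[q]}$ for $q=p^e$. So if $f\in I^{(hq-j)}$, then $fs^{bj}\in(t^{aq},s^q)$. If $bj<q$, the coefficient of $s^{bj}$ shows that $v(f)\ge aq$. Thus $v(I)\le(h-\frac1b)\gamma_v(I)$.

In general, Frobenius powers are replaced by big Cohen-Macaulay algebras (Section \ref{SecSolid}), and $s$ is replaced by the section of the perturbed divisor (Section \ref{SecSurf}). The use of such algebras and of the Brian\c con-Skoda theorem to compare powers follows \cite{HH3}, \cite{MS} and \cite{Mu}. The theorems are proven in Section \ref{SecRees}.

\section{Notation}\label{SecNot}

The maximal ideal of a local ring $R$ is denoted by $m_R$, and the integral closure of an ideal $I$ by $\overline I$. The unit ideal has infinite height and grade. We have $I^n\subset I^{(n)}$ and $I^{(m)}I^{(n)}\subset I^{(m+n)}$.

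A nonzero proper ideal $I$ of a Noetherian domain $R$ has finitely many Rees valuations $v$, and
\begin{equation}\label{eqRees}
\overline{I^n}=\{f\in R\mid v(f)\ge nv(I)\mbox{ for all Rees valuations $v$ of $I$}\}
\end{equation}
(\cite[Chapter 10]{HS}). Their valuation rings are localizations at height one primes of the normalizations of rings $R[I/x]$. By the Mori-Nagata theorem, the residue field of each is finitely generated over the residue field of its center on $R$.

Let $T$ be a complete local domain. A $T$-algebra $B$ is big Cohen-Macaulay if every system of parameters of $T$ is a regular sequence on $B$. We will use the following form of the Brian\c con-Skoda theorem.

\begin{Theorem}\label{ThmBS}
Every complete Noetherian local domain $T$ has a big Cohen-Macaulay algebra $B$ such that $\overline{J^r}\subset JB$ for all $r$ and all ideals $J$ of $T$ generated by $r$ elements.
\end{Theorem}

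In characteristic $p$ one takes the absolute integral closure $T^+$, by \cite{HH1} and \cite[Theorem 7.1]{HH2}. In equicharacteristic zero one takes the ultraproduct algebra of \cite{AS}. In mixed characteristic one takes the completion of $T^+$, which is big Cohen-Macaulay by \cite{Bh}; the containment is proven in \cite{RS}, strengthening a theorem of Heitmann. The argument of \cite{RS} applies in all three cases.

An algebra $B$ over a Noetherian domain $T$ is solid if there is a nonzero $T$-linear map $B\rightarrow T$. If $T$ is a complete local domain of dimension $d$, then $B$ is solid if and only if $H^d_{m_T}(B)\ne0$ (\cite[Corollary 2.4]{Ho}). Hence big Cohen-Macaulay algebras are solid. The next lemma is due to Hochster \cite{Ho}.

\begin{Lemma}\label{LemSolid}
Let $T\rightarrow S$ be a homomorphism of Noetherian domains and $B$ be a solid $T$-algebra. Then $B\otimes_TS$ is a solid $S$-algebra.
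\end{Lemma}

\begin{proof}
Let $\lambda:B\rightarrow T$ be a nonzero linear map and $P$ be the kernel of $T\rightarrow S$. Choose a valuation ring $W$ of the quotient field of $T$ which dominates $T_P$. The ideal $\lambda(B)$ is finitely generated, so $\lambda(B)W=cW$ for some $c\ne0$. The image of $\lambda/c$ in $W/m_W$ is a nonzero finitely generated torsion free $T/P$-module, so it has a nonzero map to $T/P\subset S$. We obtain a nonzero $T$-linear map $B\rightarrow S$, which extends to $B\otimes_TS$.
\end{proof}

\begin{Lemma}\label{LemGrade}
Let $\mfn$ be a minimal prime of a Noetherian ring $R$ and $\mfa$ be an ideal of grade $\ge i$. Then $\mfa(R/\mfn)$ has height $\ge i$.
\end{Lemma}

\begin{proof}
If $Q\supset\mfa+\mfn$ is a prime, then $\dim R_Q/\mfn R_Q\ge\depth R_Q\ge i$ by \cite[Proposition 1.2.13]{BH}.
\end{proof}

\section{Symbolic powers and solid algebras}\label{SecSolid}

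The following proposition takes the place of the containment $I^{(hq)}\subset I^{[q]}$. Here $q$ is any positive integer.

\begin{Proposition}\label{PropRoot}
Let $R$ be a Noetherian ring and $I$ be a proper ideal which is locally of finite projective dimension, with $\ell(IR_P)\le h$ for all $P\in\Ass(R/I)$. Let $R\rightarrow S'$ be a homomorphism to a complete Noetherian local domain. Suppose that $\Phi\in S'$ and $\Phi^q\in I^{(hq)}S'$. Then $\Phi\in IB'$ for some solid $S'$-algebra $B'$.
\end{Proposition}

\begin{proof}
Replace $R$ by a polynomial ring in one variable over $R$, with the variable mapping to $0\in S'$. This preserves the hypotheses, and the associated primes of $I$ now have infinite residue fields.

Write $\Phi^q=\sum_{i=1}^rc_iF_i$ with $c_i\in S'$ and $F_i\in I^{(hq)}$. The ring
$$
R_1=R[U_1,\ldots,U_r,X]\Big/\Big(X^q-\sum U_iF_i\Big)
$$
is a free $R$-module. It maps to $S'$ by $U_i\mapsto c_i$ and $X\mapsto\Phi$. Let $R_2$ be the completion of the localization of $R_1$ at the preimage of $m_{S'}$. Then $R_2$ is flat over $R$ and maps to $S'$. Choose a minimal prime $\mfn$ of $R_2$ in the kernel of this map. Let $T=R_2/\mfn$, and let $B$ be a $T$-algebra as in Theorem \ref{ThmBS}. By Lemma \ref{LemSolid}, $B'=B\otimes_TS'$ is solid. So it suffices to show that $X\in IB$.

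We first show that a nonzerodivisor $u\in R$ on $R/I$ is a nonzerodivisor on $B/IB$. By flatness, the sequence
$$
0\rightarrow R_2/IR_2\stackrel{u}{\rightarrow}R_2/IR_2\rightarrow M\rightarrow0
$$
is exact, where $M=R_2/(I,u)R_2$. Thus $M$ has a finite free resolution $G_\bullet$ over $R_2$. Let $\mfa_i$ be the ideal of minors of the $i$-th map of $G_\bullet$, of size equal to the rank of that map. By the acyclicity criterion \cite[Theorem 9.1.6]{BH}, $\mfa_i$ has grade $\ge i$. By Lemma \ref{LemGrade}, $\mfa_iT$ is the unit ideal or contains $i$ members of a system of parameters, and these are a regular sequence on $B$. The same criterion now shows that $G_\bullet\otimes B$ is acyclic. Hence $\Tor_1^{R_2}(M,B)=0$, and $u$ is a nonzerodivisor on $B/IB$.

Now let $P\in\Ass(R/I)$. There is an ideal $J\subset I$ generated by $h$ elements such that $JR_P$ is a reduction of $IR_P$. Since $F_i\in I^{hq}R_P$, there exists $u\in R\setminus P$ such that $uF_i\in\overline{J^{hq}}$ for all $i$. Thus in $T$ we have $(uX)^q\in\overline{J^{hq}T}$, so that
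$$
uX\in\overline{J^hT}\subset JB\subset IB.
$$
Therefore the ideal $\{u\in R\mid uX\in IB\}$ is not contained in any associated prime of $R/I$. By prime avoidance it contains a nonzerodivisor on $R/I$, and so $X\in IB$.
\end{proof}

\section{Thickenings of a curve on a surface}\label{SecSurf}

Throughout this section, $S$ is a complete normal local domain of dimension two with quotient field $K$, $\mfb$ is an $m_S$-primary ideal and $\mfp$ is a height one prime. Let $\ord_{\mfp}$ be the normalized valuation of $S_{\mfp}$. The normalization of $S/\mfp$ is a complete discrete valuation ring. Let $v$ be a real valuation with this valuation ring. For $f\in S_{\mfp}$, we write $v(f)$ for the value of the residue of $f$, so that $v=\infty$ on $\mfp$.

No symbolic power of $\mfp$ need be principal. Part 3) of the next lemma produces an element which is almost as good as a generator. It is the counterpart of the perturbation in \cite[Lemma 4.3]{CS}.

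\begin{Lemma}\label{LemPert}
There exist a group homomorphism $\sigma:K^*\rightarrow\RR$ and a rational number $0<\kappa\le1$ with the following properties.
\begin{enumerate}
\item[1)] $\sigma(\beta)\ge0$ for all nonzero $\beta\in S$.
\item[2)] $\sigma(\beta)=v(\beta)$ for all units $\beta$ of $S_{\mfp}$.
\item[3)] For every $\eta>0$ there exist $k\in\ZZ_{>0}$ with $\kappa k\in\ZZ$ and $y\in\mfb^{\kappa k}$ such that $\ord_{\mfp}(y)=k$ and $\sigma(y)\le\eta k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \cite{L2}, there is a projective birational morphism $Y\rightarrow\Spec S$, which is an isomorphism away from $m_S$, such that $Y$ is regular, $\mfb\mathcal O_Y=\mathcal O_Y(-Z)$ is invertible, and the strict transform $\Gamma$ of $\Spec S/\mfp$ is regular. Then $\Gamma$ is the spectrum of the valuation ring of $v$.

Let $E_1,\ldots,E_r$ be the exceptional curves. Their union is connected, it supports $Z$, and their intersection matrix is negative definite. A line bundle with positive degree on every $E_i$ is ample (\cite[Sections 12 and 14]{L1}). Negative definiteness has the following standard consequence.
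\begin{itemize}
\item[(N)] If the nonexceptional part of a $\QQ$-divisor $G$ is effective and $(G\cdot E_i)\le0$ for all $i$, then $G$ is effective.
\end{itemize}

Let $\Delta$ be the exceptional $\QQ$-divisor such that $((\Gamma+\Delta)\cdot E_i)=0$ for all $i$. It is effective by (N). If some $E_i$ had coefficient zero in $\Delta$, then by connectedness there would be such an $E_i$ which meets the support of $\Gamma+\Delta$, and this is impossible. So all coefficients of $\Delta$ are positive. Choose a rational number $0<\kappa\le1$ with $2\kappa Z\le\Delta$.

If $G$ is a divisor which does not have $\Gamma$ as a component, let $v(G)$ be the value of a local equation of $G$ at the closed point of $\Gamma$. Extend this linearly to $\QQ$-divisors. For $\beta\in K^*$, define
$$
G(\beta)=\Div_Y(\beta)-\ord_{\mfp}(\beta)(\Gamma+\Delta)\quad\mbox{ and }\quad\sigma(\beta)=v(G(\beta)).
$$
Then $\sigma$ is a homomorphism which satisfies 2). If $\beta\in S$, then $G(\beta)$ is effective by (N), which proves 1).

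Let $A$ be an exceptional divisor with $(A\cdot E_i)<0$ for all $i$. It is effective by (N). Choose $\delta\in\QQ_{>0}$ with $\delta v(A)\le\eta$. The $\QQ$-divisor $-(\Gamma+\Delta+\delta A)$ is ample. So for large and sufficiently divisible $k$, the invertible ideal sheaf $\mathcal O_Y(-k(\Gamma+\Delta+\delta A))$ has a global section $y\in H^0(Y,\mathcal O_Y)=S$ which generates it at the closed point of $\Gamma$. Then
$$
\ord_{\mfp}(y)=k\quad\mbox{ and }\quad\sigma(y)=k\delta v(A)\le\eta k.
$$
Further, $\Div_Y(y)\ge k\Delta\ge2\kappa kZ$, so $y\in\overline{\mfb^{2\kappa k}}$. Since $S$ is analytically unramified, there is a constant $c$ such that $\overline{\mfb^{n+c}}\subset\mfb^n$ for all $n$ (\cite[Chapter 9]{HS}). Taking $k$ with $\kappa k\ge c$, we obtain 3).
\end{proof}

We fix $\sigma$ and $\kappa$ as in Lemma \ref{LemPert}. The next proposition generalizes the comparison of coefficients of $s^{bj}$ made in the introduction.

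\begin{Proposition}\label{PropLayer}
Suppose that $\mfb\subset gS+\mfp$ for some $g\in\mfb$. Let $f\in S\setminus\mfp$, $0\ne y\in S$ and $l,q\in\ZZ_{>0}$ be such that $l\ord_{\mfp}(y)<q$. Let $S'$ be a normal domain which is a finite extension of $S$, and let $\Phi\in S'$ satisfy $\Phi^q=fy^l$. If $\Phi\in\mfb B$ for some solid $S'$-algebra $B$, then
$$
v(f)+l\sigma(y)\ge qv(\mfb).
$$
\end{Proposition}

\begin{proof}
We have $g\notin\mfp$ and $v(g)=v(\mfb)$. Write
$$
\Phi=bg+z\quad\mbox{ with }b\in B\mbox{ and }z\in\mfp B.
$$
Let $A=S'\otimes_SS_{\mfp}$, a semilocal principal ideal domain, and let $\mfr$ be its Jacobson radical. For every extension of $\ord_{\mfp}$ to $A$, the element $\Phi$ has order $l\ord_{\mfp}(y)/q<1$. Hence $\mfp A\subset\Phi\mfr$. So in $B_{\mfp}=B\otimes_SS_{\mfp}$ we have $b\in(\Phi/g)(1+\mfr B_{\mfp})$, and therefore
\begin{equation}\label{eqb}
b^n\in(\Phi/g)^n(1+\mfr B_{\mfp})\quad\mbox{ for all }n\ge1.
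\end{equation}

Let $\lambda:B\rightarrow S'$ be a nonzero $S'$-linear map, and extend it to $B_{\mfp}\rightarrow A$. The image of the extension is a principal ideal of $A$. After clearing a denominator, we find $b_0\in B$ such that $c=\lambda(b_0)\ne0$ generates this ideal. Then $\lambda(b_0\mfr B_{\mfp})\subset c\mfr$. By (\ref{eqb}), the element $\beta_n=\lambda(b_0b^n)$ of $S'$ has the form
$$
\beta_n=c\,(\Phi/g)^nw_n\quad\mbox{ with }w_n\in1+\mfr.
$$

Let $D$ be the degree of the quotient field of $S'$ over $K$, and let $N$ be the norm. Since $S$ is normal, $N(\beta_n)$ is a nonzero element of $S$. The ring $A$ is a finite free $S_{\mfp}$-module and $\mfr$ is nilpotent modulo $\mfp A$. Thus $N(w_n)\in1+\mfp S_{\mfp}$, and $\sigma(N(w_n))=0$. Also $N(\Phi)^q=(fy^l)^D$ and $N(g)=g^D$. By 1) and 2) of Lemma \ref{LemPert},
$$
0\le\sigma(N(\beta_n))=\sigma(N(c))+nD\left(\frac{v(f)+l\sigma(y)}{q}-v(g)\right).
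$$
As $c$ does not depend on $n$, the expression in parentheses is nonnegative.
\end{proof}

\section{Symbolic powers and Rees valuations}\label{SecRees}

We begin by realizing a given valuation on a curve in a surface which meets the zero set of the ideal in only one point.

\begin{Lemma}\label{LemSurf}
Let $R$ be a Noetherian local domain and $J$ be a proper ideal of grade $\ge2$. Let $V$ be a discrete valuation ring of the quotient field of $R$ which dominates $R$, such that $V/m_V$ is a finitely generated field extension of $R/m_R$. Then there exist $S$, $\mfb$, $\mfp$ and $v$ as in Section \ref{SecSurf}, and a homomorphism $R\rightarrow S$, such that
\begin{enumerate}
\item[1)] $\mfb=JS$, and $\mfb\subset gS+\mfp$ for some $g\in J$.
\item[2)] The restriction of $v$ to $R$ is the valuation of $V$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Lift a transcendence basis of $V/m_V$ over $R/m_R$ to $V$. Sending variables $U=(U_1,\ldots,U_e)$ to these lifts gives a local homomorphism $R[U]_{m_RR[U]}\rightarrow V$ whose residue field extension is finite. Let $R'$ be the completion of the source. Then $R'$ is flat over $R$, and $\hat V$ is a finite $R'$-module.

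Let $T$ be the quotient of $R'$ by a minimal prime contained in the kernel of $R'\rightarrow\hat V$. Let $d=\dim T$ and let $\mfq$ be the kernel of $T\rightarrow\hat V$. Then $\dim T/\mfq=1$ and $JT\not\subset\mfq$, so $JT+\mfq$ is $m_T$-primary. By Lemma \ref{LemGrade}, $\dim T/JT\le d-2$. By prime avoidance, there are $z_1,\ldots,z_{d-2}\in\mfq$ such that $JT+(z_1,\ldots,z_{d-2})$ is $m_T$-primary. Since $T$ is a complete local domain, there is a prime $\mfq_1$ with
$$
(z_1,\ldots,z_{d-2})\subset\mfq_1\subset\mfq\quad\mbox{ and }\quad\dim T/\mfq_1=2.
$$
Set $T_1=T/\mfq_1$. The ideal $JT_1$ is primary to the maximal ideal.

Let $V_0\subset\hat V$ be the normalization of $T/\mfq$. Choose generators $g_1,\ldots,g_r$ of $J$ such that $g=g_1$ generates $JV_0$. In $V_0$ we have $g_i=c_ig$ with $c_i\in V_0$. Let $\mfp^+$ be a prime of the absolute integral closure $T_1^+$ lying over $\mfq/\mfq_1$. Then $T_1^+/\mfp^+$ is an absolute integral closure of $T/\mfq$, so it contains $V_0$. Lift the $c_i$ to $\tilde c_i\in T_1^+$.

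Let $S$ be the normalization of $T_1[\tilde c_1,\ldots,\tilde c_r]$ and let $\mfp=\mfp^+\cap S$. Then $S$ is finite over $T_1$, so it is a complete normal local domain of dimension two, and $JS$ is $m_S$-primary. We have $g_i-\tilde c_ig\in\mfp$, which gives 1). The normalization of $S/\mfp$ is a finite extension of $V_0$, so its valuation can be scaled to satisfy 2).
\end{proof}

\begin{Theorem}\label{ThmV}
Let $R$, $I$ and $h$ be as in Theorem \ref{ThmB}, and let $v$ be a Rees valuation of $I$. Then there exists $0<\epsilon\le\frac12$ such that
$$
v(I)\le(h-\epsilon)\gamma_v(I).
$$
\end{Theorem}

\begin{proof}
We must find $\epsilon$ such that
\begin{equation}\label{eqGoal}
(h-\epsilon)v(f)\ge mv(I)\quad\mbox{ for all }m\ge1\mbox{ and all nonzero }f\in I^{(m)}.
\end{equation}
Let $Q$ be the center of $v$ on $R$. Since $I^{(m)}\subset(IR_Q)^{(m)}$, we may replace $R$ by $R_Q$.

Case 1: Suppose that $I$ has grade $\ge2$. Let $R\rightarrow S$, $\mfb=IS$ and $\mfp$ be given by Lemma \ref{LemSurf}, and let $\sigma$ and $\kappa$ be given by Lemma \ref{LemPert}. We will prove (\ref{eqGoal}) with $\epsilon=\kappa/2$.

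Fix a nonzero $f\in I^{(m)}$. Its image in $S$ is not in $\mfp$, as $v(f)<\infty$. Let $\eta>0$, and choose $k$ and $y$ by 3) of Lemma \ref{LemPert}. Choose $q\in\ZZ_{>0}$ such that
$$
l=\frac q{2k}\quad\mbox{ and }\quad e=\frac{(h-\epsilon)q}{m}
$$
are integers. Then $me+\kappa kl=hq$, so that
$$
f^ey^l\in I^{(me)}I^{\kappa kl}S\subset I^{(hq)}S.
$$
Let $\Phi$ be a $q$-th root of $f^ey^l$ in an algebraic closure of the quotient field of $S$. Let $S'$ be the normalization of $S[\Phi]$, which is a complete local domain finite over $S$. By Proposition \ref{PropRoot}, $\Phi\in\mfb B$ for a solid $S'$-algebra $B$. Since $l\ord_{\mfp}(y)=q/2<q$, Proposition \ref{PropLayer} applies to $f^e$, and gives
$$
ev(f)\ge qv(I)-l\sigma(y)\ge q\left(v(I)-\frac\eta2\right).
$$
Thus $(h-\epsilon)v(f)\ge m(v(I)-\eta/2)$. The number $\epsilon$ does not depend on $\eta$, so (\ref{eqGoal}) follows by letting $\eta$ tend to zero.

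Case 2: Suppose that $I$ has grade one. A nonzero ideal of finite projective dimension in a local ring can be written as $I=aJ$, where $a$ is a nonzerodivisor and $J$ has grade $\ge2$, possibly with $J=R$ (\cite{Mac}, \cite{BE}). If $R$ is regular, this is just unique factorization.

Let $f\in I^{(m)}$. If $P\in\Ass(R/a^mR)$, then $\depth R_P=1$. Hence $J\not\subset P$, $IR_P=aR_P$ and $P\in\Ass(R/I)$. Thus $f\in a^mR_P$ for all such $P$, and $f=a^mf'$ with $f'\in R$. If $J=R$, then (\ref{eqGoal}) holds with $\epsilon=\frac12$, because $h\ge2$.

Suppose that $J\ne R$. Since $R/J\cong aR/I$, we have $\Ass(R/J)\subset\Ass(R/I)$, and so $f'\in J^{(m)}$. The ideals $I$ and $J$ are isomorphic as modules and have isomorphic Rees algebras, so $J$ satisfies the hypotheses with the same $h$. In Case 1 we used only that the valuation ring of $v$ is as in Lemma \ref{LemSurf}. That argument therefore gives $0<\epsilon\le\frac12$, independent of $f$ and $m$, such that $(h-\epsilon)v(f')\ge mv(J)$. Since $h-\epsilon\ge1$,
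$$
(h-\epsilon)v(f)\ge mv(a)+mv(J)=mv(I).\qedhere
$$
\end{proof}

We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\epsilon$ be the smallest of the numbers which Theorem \ref{ThmV} gives for the Rees valuations $v$ of $I$. If $f\in I^{(m)}$ and $m\ge(h-\epsilon)n$, then $v(f)\ge m\gamma_v(I)\ge nv(I)$ for each $v$. Hence $f\in\overline{I^n}$ by (\ref{eqRees}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC} and Theorem \ref{ThmA}]
A regular ring is a finite product of regular domains, so in Theorem \ref{ThmA} we may assume that $R$ is a domain and $I$ is nonzero and proper. Theorem \ref{ThmB} then applies, since $\ell(IR_P)\le\dim R_P$.

In both statements there is an integer $c\ge1$ such that $\overline{I^{n+c}}\subset I^n$ for all $n$. For an excellent domain this follows from the finiteness of the normalization of the Rees algebra of $I$. For a regular ring it is the Brian\c con-Skoda theorem of Lipman and Sathaye (\cite[Theorem 13.3.3]{HS}). By Theorem \ref{ThmB},
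\begin{equation}\label{eqLin}
I^{(m)}\subset I^n\quad\mbox{ whenever }m\ge(h-\epsilon)(n+c).
\end{equation}
In particular, $I^{(hn-C)}\subset I^n$ for $n\ge(C+hc)/\epsilon$. This proves Corollary \ref{CorC} and 1) of Theorem \ref{ThmA}.

For 2) we argue as in \cite{DD}. Suppose that $R$ is regular and $I^{(m)}\not\subset I^n$. If $n\ge2hc/\epsilon$, then (\ref{eqLin}) gives $m/n<h-\epsilon/2$. If $n<2hc/\epsilon$, then Theorem \ref{ThmELS} gives $m/n\le h-1/n$. Thus
$$
\rho(I)\le h-\frac{\epsilon}{2hc}<h.\qedhere
$$
\end{proof}

We end with two examples. The first is the star configuration used in \cite{BoH}.

\begin{Example}\label{Ex1}
For each $h\ge2$, there is no $\epsilon>0$ for which Theorem \ref{ThmB} holds for all radical ideals of height $h$ in polynomial rings.
\end{Example}

Let $R=k[x_1,\ldots,x_d]$, where $k$ is a field and $d\ge h$. Let $I$ be the intersection of all primes generated by $h$ of the variables. Then $I$ is generated in degree $d-h+1$, and $(x_1\cdots x_d)^m\in I^{(hm)}$. Comparing degrees, $I^{(hm)}\not\subset\overline{I^n}$ if $dm<(d-h+1)n$. Hence $\epsilon\le h(h-1)/d$, and $d$ is arbitrary.

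\begin{Example}\label{Ex2}
There is a height two prime $P$ in a normal hypersurface ring such that $P^{(2n-1)}\not\subset\overline{P^n}$ for all $n\ge2$.
\end{Example}

Let $R=k[x,y,z,w]/(xy-z^3)$ and $P=(x,z,w)$. Since $y\notin P$, we have $x\in P^{(3)}$. So for $n\ge2$,
$$
x^{n-1}\in P^{(3n-3)}\subset P^{(2n-1)}.
$$
The image of $P$ in $R/(y,z,w)=k[x]$ is $(x)$, so $x^{n-1}\notin\overline{P^n}$. Thus the assumption of finite projective dimension cannot be removed from Theorem \ref{ThmB} or Corollary \ref{CorC}.

\end{document}
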